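\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=2.5cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\codim}{codim}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
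\newcommand{\fu}{\mathfrak{u}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Cohomology of $\mathrm{Aut}(F_n)$ with bivariant twisted coefficients in a uniform range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cohomology of $\Aut(F_n)$ in degrees $k\le (n-5)/2$ with coefficients in any tensor product of $H_1(F_n;\bQ)$ and its dual, with no bound on the number of tensor factors. It follows that for $k\ge5$ the $k$th cohomology with irreducible algebraic coefficients is stable once $n\ge 3k$. This bound is optimal, and confirms an expectation of Miller, Patzt, Petersen and Randal-Williams.
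\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $F_n$ be the free group of rank $n$ and put $H=H(n):=H_1(F_n;\bQ)$. The \emph{bivariant twisted coefficients} for $\Aut(F_n)$ are the representations
$$K^{p,q}(n):=H^{\otimes p}\otimes (H^*)^{\otimes q},\qquad p,q\ge0,$$
on which $\Sigma_p\times\Sigma_q$ also acts. The inclusion $\Aut(F_n)\to\Aut(F_{n+1})$ and the projection $K^{p,q}(n+1)\to K^{p,q}(n)$ induce restriction maps in cohomology. Their inverse limit is the \emph{stable cohomology}.

The stable cohomology was determined by Galatius \cite{Gal} for $p=q=0$, and by Djament, Vespa and Randal-Williams \cite{DV,Dja,Ves,RW} when one of $p,q$ is zero. The general case is due to Lindell. Let $\cP_{p,q}$ be the vector space on the set of partitions of $\{1,\ldots,p\}$ in which $q$ of the parts carry the distinct labels $1,\ldots,q$.

\begin{theorem}[{\cite[Theorem A]{Lin}}]\label{thm:Lindell}
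For $2k\le n-p-q-3$, the group $H^k(\Aut(F_n);K^{p,q}(n))$ is stable. It is isomorphic to $\cP_{p,q}\otimes\sgn_p\otimes\sgn_q$ if $k=p-q$, and is zero otherwise.
\end{theorem}

\noindent This says nothing once $p+q$ is as large as $n$. Miller, Patzt, Petersen and Randal-Williams \cite[Theorem 1.2]{MPPRW} found a range that is independent of the coefficients, by passing to irreducible representations. Their theorem determines the cohomology with all algebraic coefficients in degrees up to roughly $n/4$. They observed that uniform stability cannot hold with a slope larger than $1/3$, and stated the expectation that $1/3$ is attained.

In this paper we remove $p+q$ from the range of Theorem \ref{thm:Lindell} and keep the slope $1/2$. The answer must therefore include unstable groups. To describe it, let $\cP'_{p,q}\subseteq\cP_{p,q}$ be spanned by the partitions with no labeled part of size one. For partitions $\lambda$ of $p$ and $\mu$ of $q$, let $m_{\lambda\mu}$ be the multiplicity in $\cP'_{p,q}\otimes\sgn_p\otimes\sgn_q$ of the irreducible representation indexed by $(\lambda,\mu)$. Note that
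\begin{equation}\label{eq:size}
m_{\lambda\mu}\neq0\ \text{ and }\ |\lambda|-|\mu|=k\quad\Longrightarrow\quad |\mu|\le k\ \text{ and }\ |\lambda|\le 2k.
\end{equation}
Writing $\bS$ for (skew) Schur functors and $\zeta'$ for the conjugate of a partition $\zeta$, define virtual representations of $\GL_n$ by
$$[\lambda;\mu]_n:=\sum_\zeta(-1)^{|\zeta|}\,\bS_{\lambda/\zeta}H\otimes\bS_{\mu/\zeta'}H^*,\qquad W_k(n):=\sum_{|\lambda|-|\mu|=k}m_{\lambda\mu}\,[\lambda;\mu]_n.$$
For example, $W_0(n)=\bQ$ and $W_1(n)=\Hom(H,\Lambda^2H)$. Our main result is the following.

\begin{mainthm}\label{thm:A}
Suppose that $2k\le n-5$. Then $W_k(n)$ is an actual representation, and for all algebraic representations $V$ of $\GL_n$ there is an isomorphism, natural in $V$,
$$H^k(\Aut(F_n);V)\cong\Hom_{\GL_n(\bZ)}(W_k(n),V).$$
In particular this determines $H^k(\Aut(F_n);K^{p,q}(n))$ as a $\Sigma_p\times\Sigma_q$-representation for all $p,q\ge0$.
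\end{mainthm}

\noindent We can also say precisely when the answer agrees with that of Theorem \ref{thm:Lindell}.

\begin{mainthm}\label{thm:B}
Let $p,q\ge0$ be arbitrary, and suppose that $2k\le n-5$.
\begin{enumerate}[(i)]
\item $H^k(\Aut(F_n);K^{p,q}(n))=0$ unless $k\equiv p-q \pmod{2n}$.
\item If $k=p-q$, the restriction map from the stable cohomology,
$$\cP_{p,q}\otimes\sgn_p\otimes\sgn_q\longrightarrow H^{p-q}(\Aut(F_n);K^{p,q}(n)),$$
is surjective. It is an isomorphism if and only if $n\ge 2p-q$.
\end{enumerate}
\end{mainthm}

\noindent The congruence in (i) cannot be replaced by an equality, since $\det^2\subseteq K^{2n,0}(n)$ is invariant. The failure of injectivity for $n<2p-q$ holds without the hypothesis $2k\le n-5$. So for $p\ge q\ge5$, the stable range in degree $p-q$ is exactly $n\ge2p-q$, where Theorem \ref{thm:Lindell} requires $n\ge 3p-q+3$.

Let $V_{\lambda\mu}(n)$ be the irreducible representation of highest weight $(\lambda_1,\lambda_2,\ldots,-\mu_2,-\mu_1)$ if $l(\lambda)+l(\mu)\le n$, and zero otherwise. Here $l$ is the number of parts. Every irreducible algebraic representation is isomorphic over $\GL_n(\bZ)$ to some $V_{\lambda\mu}(n)$ with $-n\le|\lambda|-|\mu|\le n$.

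\begin{mainthm}\label{thm:C}
Suppose that $-n\le|\lambda|-|\mu|\le n$ and $n\ge\max(3k,2k+5)$. Then for all $n'\ge n$ the restriction
$$H^k(\Aut(F_{n'});V_{\lambda\mu}(n'))\longrightarrow H^k(\Aut(F_n);V_{\lambda\mu}(n))$$
is an isomorphism. These groups have dimension $m_{\lambda\mu}$ if $k=|\lambda|-|\mu|$, and vanish otherwise.
\end{mainthm}

\noindent The example of \cite{MPPRW} shows that $3k$ cannot be lowered: for $(\lambda,\mu)=((1^{2k}),(1^k))$ we have $m_{\lambda\mu}=1$ but $V_{\lambda\mu}(3k-1)=0$. Thus the optimal uniform slope is $1/3$, and Theorem \ref{thm:C} is sharp for every $k\ge5$. We do not claim sharpness for $k\le4$. Nor do we know whether the slope $1/2$ or the constant $5$ in Theorem \ref{thm:A} is optimal.

\subsection{Some relations to other results}

\subsubsection{Other stable ranges} Theorem \ref{thm:Lindell} is an input to our proof, although we use only the stable groups and not the range. A footnote in \cite{MPPRW} notes that the range of stability for $V_{\lambda\mu}$ can be improved to $k<\frac45(n-|\lambda|-|\mu|)$. For coefficients that are small compared to $n$, this reaches higher degrees than Theorem \ref{thm:A}.

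\subsubsection{The $\mathrm{IA}$-automorphism group} For $n\ge3k$, the representation $W_k(n)$ is the one that Katada \cite{Kat} identified with the $k$th Albanese homology of $\mathrm{IA}_n=\ker(\Aut(F_n)\to\GL_n(\bZ))$. The homology of Torelli groups of surfaces was recently shown by Gaifullin \cite{Gai} to be algebraic in a range. We use no statement of this kind about $\mathrm{IA}_n$.

\subsubsection{Sources of the method} The expression $[\lambda;\mu]_n$ is Koike's universal character \cite{Koi}. It equals $V_{\lambda\mu}(n)$ when $l(\lambda)+l(\mu)\le n$. Its relation to Koszul complexes and Bott's theorem was developed by Sam, Snowden and Weyman \cite{SSW}. Howe duality is used to treat all irreducible coefficients at once in \cite{BDPW}, in the setting of braid groups. Bounding the generators of an algebra of chains is the approach to stability of Galatius, Kupers and Randal-Williams \cite{GKRW}, and \cite{MPPRW} proceeds by comparing such algebras for $\Aut(F_n)$ and $\GL_n(\bZ)$. We compare with the coordinate ring of a union of Grassmannians instead. Our estimate for torsion is analogous to that of Church and Ellenberg \cite{CE} for FI-modules.

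\subsection{Cohomology of outer automorphism groups} Kawazumi \cite[Theorem 7.1]{Kaw} proved that $H^k(\Aut(F_n);V)\cong H^k(\Out(F_n);V)\oplus H^{k-1}(\Out(F_n);V\otimes H^*)$. By induction on $k$, Theorem \ref{thm:A} gives the following.

\begin{corollary}
For $2k\le n-5$ and every algebraic representation $V$,
$$\dim H^k(\Out(F_n);V)=\sum_{j=0}^k(-1)^j\dim\Hom_{\GL_n(\bZ)}\left(W_{k-j}(n)\otimes H^{\otimes j},V\right).$$
\end{corollary}

\subsection{Overview of the paper} Section \ref{sec:prel} collects facts about homogeneous bundles on Grassmannians and states a vanishing theorem. In Section \ref{sec:algebra} we assemble the twisted chains of all the groups $\Aut(F_n)$ into a commutative differential graded algebra $\bR$. Its zeroth homology $A$ is the coordinate ring of a union $X$ of Grassmannians, so $H_k(\bR)$ defines a sheaf $\cH_k$ on $X$. This sheaf is determined by the stable homology. The proof in Section \ref{sec:proof} then has four steps.
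\begin{enumerate}[I.]
\item We filter $\bR$ by the symmetric powers of a complex $N$ of free $A$-modules, whose generators in degree $d$ have rank at most $d+2$.
\item We identify the homology sheaves of $N$.
\item We show that $H_k(\bR)$ agrees in rank $n$ with the global sections of $\cH_k(n)$ when $n\ge 2k+5$.
\item We compute these sections as an Euler characteristic.
\end{enumerate}
The vanishing theorem is needed in the last two steps. Its proof is independent of the rest and is given in Section \ref{sec:vanishing}.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions}
\begin{itemize}
\item We work over $\bQ$. Algebraic representations are finite dimensional.
\item The Zariski closure of $\GL_n(\bZ)$ is $\{\det=\pm1\}$. Hence irreducible algebraic representations stay irreducible over $\GL_n(\bZ)$, and two of them become isomorphic exactly when they differ by an even power of $\det$.
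\item We fix $E=\bQ^r$ and $G=\GL(E)$. Our algebras and modules are $G$-equivariant. They have a homological degree and a second grading, called \emph{rank}. Koszul signs refer to the sum of the homological degree and the weight of the center of $G$.
\end{itemize}

\subsection{Homogeneous bundles} For $0\le a\le r$, let $X_a=G/P$ be the Grassmannian of $a$-dimensional quotients of $E$. It carries the tautological sequence $0\to\cS\to E\otimes\cO\to\cQ\to0$, and $\cO(1)=\det\cQ$. Write $E=E_1\oplus E_0$, where $E_0$ is the fiber of $\cS$ at the base point. Then $P$ has Levi factor $L=\GL(E_1)\times\GL(E_0)$ and nilradical $\fu=E_1^*\otimes E_0$. Equivariant coherent sheaves on $X_a$ are vector bundles, and correspond to $P$-modules. We regard $E_1$ and $E_0$ as the $P$-modules corresponding to $\cQ$ and $\cS$.

The irreducible bundles are $\bS_{(\theta_1,\ldots,\theta_a)}\cQ\otimes\bS_{(\theta_{a+1},\ldots,\theta_r)}\cS$. Their cohomology is given by Bott's theorem \cite{Bott}, \cite[Chapter 4]{Wey}. It vanishes if two of the numbers $\theta_j-j$ coincide. Otherwise it is $\bS_\nu E$, where $(\nu_j-j)$ is the decreasing rearrangement of $(\theta_j-j)$, and it lies in the degree given by the number of inversions.

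\begin{definition}
An equivariant bundle is \emph{dominant} if all its composition factors satisfy $\theta_a\ge\theta_{a+1}$. If $X_a$ is a point, all bundles are dominant.
\end{definition}

\begin{lemma}\label{lem:dominant}
\begin{enumerate}[(i)]
\item Subquotients and tensor products of dominant bundles are dominant, and $\cO(1)$ is dominant.
\item If $\cD$ is dominant, then $\cD(-1)$ has no higher cohomology.
\item If $Y$ is a representation of $G$ with weights in $[0,m]^r$, then $Y\otimes\cO(m)$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
A highest weight in a tensor product of irreducible $L$-modules is obtained from the sum of their highest weights by subtracting simple roots of $L$. This does not decrease $\theta_a-\theta_{a+1}$, which gives (i). Part (ii) follows from Bott's theorem. In (iii), the inequality $\theta_a\ge\theta_{a+1}$ holds for every weight of the fiber.
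\end{proof}

\subsection{Skew Howe duality} We use the decomposition
\begin{equation}\label{eq:Howe}
\Lambda(H\otimes E)=\bigoplus_w\bS_wH\otimes\bS_{w'}E,
\end{equation}
where $w$ runs over the partitions with at most $n$ parts and $w_1\le r$. Dualizing the factor $\Lambda(H\otimes E_1)$ gives
\begin{equation}\label{eq:B}
\Lambda(H\otimes E)\cong B_n\otimes(\det E_1)^n\otimes(\det H)^a,\qquad B_n:=\Lambda(H^*\otimes E_1^*\oplus H\otimes E_0).
\end{equation}
An element $u\in\fu$ acts on $B_n$ as multiplication by $\omega\otimes u$, where $\omega\in H^*\otimes H$ is the canonical element.

Let $T=\bQ\oplus\fu$ be the $P$-module with $u\cdot1=u$ and $u\cdot\fu=0$, and let $\cT$ be the corresponding bundle. Suppose that $M$ is a tensor product of copies of $T$ and of Schur functors of $E_1^*$ and $E_0$. It has a natural filtration whose pieces are of the form $\bS_\beta E_1^*\otimes\bS_\alpha E_0$. Let
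$$\cK_n(M):=(M^*\otimes\Lambda\fu\otimes B_n)_L$$
be the $L$-coinvariants in the Chevalley--Eilenberg chain complex of $\fu$, formed with spaces $E_1,E_0$ of \emph{large} dimension. This complex of $\GL_n$-representations is independent of these dimensions. By the dual Cauchy formula, its Euler characteristic satisfies
\begin{equation}\label{eq:Euler}
\chi\left(\cK_n(\bS_{\lambda'}E_1^*\otimes\bS_{\mu'}E_0)\right)=[\lambda;\mu]_n^*.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $0<a<r$, and suppose that all pieces of $M$ satisfy $\alpha_1,\beta_1\le n+1$. Let $\mathcal M$ be the corresponding bundle on $X_a$. Then $H^i(X_a;\mathcal M(n))$ is a sum of representations $\bS_{w'}E$ with $w$ as in \eqref{eq:Howe}. The multiplicity of $\bS_{w'}E$ equals that of $\bS_wH\otimes\det^{-a}$ in $H_i(\cK_n(M))$.
\end{lemma}

\begin{proof}
After twisting by $\cO(n)$, a nonzero piece has weight $\theta=(n-\beta_a,\ldots,n-\beta_1,\alpha_1,\ldots,\alpha_{r-a})$. By the hypotheses, all $\theta_j-j$ lie in $[-r,n-1]$. So the weight $\nu$ in Bott's theorem lies in $[0,n]^r$, which is the first claim.

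By \cite{Bott}, the multiplicity of $\bS_\nu E$ in $H^i(X_a;\mathcal M(n))$ is the dimension of
$$H_i\left(\fu;M^*\otimes(\det E_1)^{-n}\otimes\bS_\nu E\right)_L.$$
By \eqref{eq:Howe} and \eqref{eq:B}, the second claim therefore holds for the complex $\cK'$ formed with the actual spaces $E_1,E_0$ in place of large ones.

Now $\cK'$ is a subcomplex of $\cK_n(M)$. The quotient is filtered by the complexes $\cK_n(\bS_\beta E_1^*\otimes\bS_\alpha E_0)$ with $l(\alpha)>r-a$ or $l(\beta)>a$. By what we have just proved, their homology is computed by Bott's theorem on a large Grassmannian, say of $a'$-dimensional quotients. It is zero or of the form $\bS_vH\otimes\det^{-a'}$, with $v=\nu'$.

If $l(\alpha)>r-a$, put $j_0=a'+l(\alpha)$. Since $l(\alpha)\ge2$, we have $\theta_j-j\ge1-j_0$ for all $j\le j_0$. Hence $\nu_{j_0}\ge1$, and $v_1-a'>r-a$. If $l(\beta)>a$, put $j_0=a'-l(\beta)+1$. Since $l(\beta)\ge2$, we have $\theta_j-j<n-j_0$ for all $j\ge j_0$. Hence $\nu_{j_0}<n$, and $v_n-a'<-a$. In both cases the homology is not of the form $\bS_wH\otimes\det^{-a}$ with $w$ as in \eqref{eq:Howe}.
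\end{proof}

\subsection{A key vanishing theorem} For $0<a<r$, define a bundle $\cU$ by the exact sequence
\begin{equation}\label{eq:U}
0\to\Lambda^2\cQ^*\otimes\cS\to\cT\otimes\cQ^*\to\cU\to0.
\end{equation}
It is a nonsplit extension $0\to\Sym^2\cQ^*\otimes\cS\to\cU\to\cQ^*\to0$. It is the only such equivariant bundle, since the $L$-map $\fu\otimes E_1^*\to\Sym^2E_1^*\otimes E_0$ is unique up to a scalar.

\begin{proposition}\label{prop:vanishing}
For all $j\ge0$ and all dominant $\cD$, the bundle $\cU^{\otimes j}\otimes\cD(2j-1)$ has no higher cohomology.
\end{proposition}

\noindent This is proved in Section \ref{sec:vanishing}. Applying Bott's theorem to the composition factors would only give the twist $3j-1$. The difference is the reason that Theorem \ref{thm:A} has slope $1/2$ while Theorem \ref{thm:C} has slope $1/3$.

\section{The algebra of twisted chains}\label{sec:algebra}

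\subsection{Graphs} We consider connected basepointed graphs without separating edges, in which all vertices other than the basepoint have valence at least three. The \emph{degree} of such a graph of rank $n$ is $2n-h$, where $h$ is the valence of the basepoint.

The spine $\mathbb K_n$ of Auter space is a contractible cube complex on which $\Aut(F_n)$ acts with finite stabilizers. It has a $d$-cube for each marked graph $\Gamma$ of rank $n$ together with a forest $\Phi\subseteq\Gamma$ of $d$ edges. The faces are obtained by collapsing an edge of $\Phi$ or by removing it from $\Phi$. The graphs of degree at most $k$ span a subcomplex $\mathbb K_{n,k}$ of dimension at most $k$. The Degree Theorem of Hatcher and Vogtmann says that $\mathbb K_{n,k}$ is $(k-1)$-connected; see \cite{HV1,HV2} and also \cite{MZ}.

\begin{proposition}\label{prop:R}
There is a commutative differential graded algebra $\bR$ whose homology in rank $n$ is
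$$H_*(\bR)_n=H_*(\Aut(F_n);\Lambda(H(n)\otimes E)),$$
with the product induced by $\Aut(F_m)\times\Aut(F_n)\to\Aut(F_{m+n})$. As a graded algebra $\bR$ is free. Its generators of rank $m$ form a finite dimensional representation with weights in $[0,m]^r$, and lie in homological degrees $\ge m-1$. In rank one, $\bR$ is $\Lambda^{\mathrm{even}}E$ in degree zero.
\end{proposition}

\begin{proof}
The complex $C_*(\mathbb K_n)\otimes_{\Aut(F_n)}\Lambda(H\otimes E)$ computes the homology in question. It is the sum, over isomorphism classes of pairs $(\Gamma,\Phi)$, of the spaces
$$\left(\det(\bQ\Phi)\otimes\Lambda(H_1(\Gamma)\otimes E)\right)_{\Aut(\Gamma,\Phi)}.$$
The wedge sum of graphs makes the sum of these complexes over $n$ into a commutative differential graded algebra. It is freely generated by the summands for which the complement of the basepoint in $\Gamma$ is connected.

Filter this algebra by the degree of $\Gamma$, which is additive. The associated graded differential involves only faces that keep the valence of the basepoint, so it preserves the space of generators. Hence the $E^1$-page is the free algebra on the homology of that space.

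By the Degree Theorem, $C_*(\mathbb K_{n,k},\mathbb K_{n,k-1})$ has homology only in its top degree $k$. It consists of projective $\bQ[\Aut(F_n)]$-modules, so this remains true with twisted coefficients. Thus the $E^1$-page is a single row, on which the homological degree equals the degree of the graphs. We let $\bR$ be this row with the differential $d^1$.

If $\Gamma$ has rank $m$ and the complement of its basepoint is connected, then $h\le m+1$. So the degree of $\Gamma$ is at least $m-1$. In rank one the only graph is the circle.
\end{proof}

\subsection{Low degrees} Put $A:=H_0(\bR)$, and let $X$ be the disjoint union of the $X_a$ with $a$ even.

\begin{lemma}\label{lem:A}
The algebra $A$ is the homogeneous coordinate ring of $X\subseteq\mathbb P(\Lambda^{\mathrm{even}}E)$, and $A_n=H^0(X;\cO(n))$ for $n\ge1$. It is Koszul. The $A$-module $H_1(\bR)$ is generated in ranks $\le2$.
\end{lemma}

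\begin{proof}
By \eqref{eq:Howe}, $A_n=\bigoplus_{a\text{ even}}\bS_{(n^a)}E$ for $n\ge1$, and $A$ is generated in rank one. Each $\bS_{(n^a)}E$ occurs just once in $(\Lambda^{\mathrm{even}}E)^{\otimes n}$, so $A$ is the coordinate ring of $X$. The Pl\"ucker straightening relations, together with the products of coordinates belonging to different components, form a quadratic Gr\"obner basis. Hence $A$ is Koszul.

Let $n\ge3$ and let $V$ be algebraic. Then $H_1(\GL_n(\bZ);V)=0$ by \cite[\S16]{BMS}. So $H_1(\Aut(F_n);V)$ is a quotient of $(H_1(\mathrm{IA}_n)\otimes V)_{\GL_n(\bZ)}$. By Magnus \cite{Mag}, $\mathrm{IA}_n$ is the normal closure in $\Aut(F_n)$ of $x_1\mapsto x_2x_1x_2^{-1}$, which lies in $\Aut(F_2)$. Hence $H_1(\bR)_n=H_1(\bR)_2\cdot A_{n-2}$.
\end{proof}

\subsection{Stable homology as a sheaf} Let $\cH_k$ be the equivariant sheaf on $X$ associated to the graded $A$-module $H_k(\bR)$. Fix an even $a$ and a generator $\sigma$ of $\Lambda^aE_1\subseteq A_1$. The open set $X_a^\circ=\{\sigma\ne0\}$ is the big cell around the base point. Under \eqref{eq:B}, multiplication by $\sigma$ is the usual stabilization map. Therefore
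\begin{equation}\label{eq:Theta}
\Theta:=\bigoplus_kH^0(X_a^\circ;\cH_k)=\varinjlim_nH_*(\Aut(F_n);B_n).
\end{equation}
Define $L$-modules
$$U_0:=E_1^*\otimes E_0,\qquad U_d:=(\Sym^{d+1}E_1^*\otimes E_0)\oplus\Sym^dE_1^*\quad(d\ge1).$$

\begin{proposition}\label{prop:stable}
The algebra $\Theta$ is $L$-equivariantly isomorphic to the polynomial algebra on $\bigoplus_{d\ge0}U_d$, with $U_d$ in homological degree $d$. The fiber of $\cH_k$ at the base point of $X_a$ is, as an $L$-module,
$$\Sym\Big(\bigoplus_{d\ge1}U_d\Big)_k=\bigoplus_{|\lambda|-|\mu|=k}\left(\bS_{\lambda'}E_1^*\otimes\bS_{\mu'}E_0\right)^{\oplus m_{\lambda\mu}}.$$
\end{proposition}

\begin{proof}
The diagonal of $\Aut(F_n)$ and the coproduct of the exterior algebra $B_n$ give a coproduct on $H_*(\Aut(F_n);B_n)$. It is compatible with products, and $\sigma$ is grouplike. So $\Theta$ is a commutative and cocommutative Hopf algebra. It is connected for the sum of the homological degree and the degree in $B_n$. By the Milnor--Moore theorem \cite{MM}, it is the free graded commutative algebra on its primitives.

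The part of $B_n$ of degree $p$ in $E_1^*$ and $q$ in $E_0$ is
$$\left(K^{p,q}(n)^*\otimes\sgn_p\otimes\sgn_q\right)\otimes_{\Sigma_p\times\Sigma_q}\left(E_1^{*\otimes p}\otimes E_0^{\otimes q}\right).$$
By Theorem \ref{thm:Lindell}, the corresponding part of $\Theta$ is $\cP_{p,q}\otimes_{\Sigma_p\times\Sigma_q}(E_1^{*\otimes p}\otimes E_0^{\otimes q})$, in homological degree $p-q$. In particular $\Theta$ is even. Splitting a partition into its parts shows that $\Theta\cong\Sym(\bigoplus_dU_d)$ as a graded $L$-module. The character of a polynomial algebra determines that of its generators, so the first claim follows.

The subalgebra $\Sym U_0$ is the coordinate ring of $X_a^\circ$, and the base point is the origin. Passing to the fiber thus discards the labeled parts of size one, which replaces $\cP_{p,q}$ by $\cP'_{p,q}$.
\end{proof}

\section{Cohomology in the uniform range}\label{sec:proof}

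\subsection{Idea of proof} For a differential graded module $C$ over $A$, or over a model of $\bR$, write $\cH_k(C)$ for the sheaf associated to $H_k(C)$. There are natural maps
$$\gamma_{k,n}:H_k(C)_n\longrightarrow H^0(X;\cH_k(C)(n)).$$

\begin{definition}
We call $C$ \emph{good} if $\gamma_{k,n}$ is surjective whenever $n\ge2k+3$ and injective whenever $n\ge2k+5$.
\end{definition}

\noindent We will show that $\bR$ is good. A generator of rank $m$ causes a loss of $2m$ in Bott's theorem, so we need generators whose rank is close to their degree. This fails for products of generators, which is why we pass to a conormal complex and treat its tensor factors one at a time.

\subsection{Step 1: The conormal complex}

\begin{lemma}\label{lem:N}
There are an algebra $\bR'$ quasi-isomorphic to $\bR$, a differential ideal $\fa\subseteq\bR'$ lying in positive ranks, and a complex $N$ of free $A$-modules with the following properties.
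\begin{enumerate}[(i)]
\item There are quasi-isomorphisms $\fa^j/\fa^{j+1}\to\Sym_A^jN$ for $j\ge0$, compatible with products.
\item We have $N_d=0$ for $d\le0$. For $d\ge1$, $N_d=\bigoplus_mY_{m,d}\otimes A(-m)$, where $m\le\min(2d,d+2)$ and $Y_{m,d}$ is finite dimensional with weights in $[0,m]^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde A=\Sym(Z)\to A$ be an equivariant minimal model. The generators $Z_m$ of rank $m$ embed, with a shift of homological degree by one, in $\Tor^A(\bQ,\bQ)_m$; see \cite[\S7.2]{Avr}. Since $A$ is Koszul, $Z_m$ lies in degree $m-1$ and is a subquotient of $A_1^{\otimes m}$.

Lift $\bR\to A$ to a map $\bR\to\tilde A$. It is an isomorphism in rank one. Adjoin contractible generators, setting
$$\bR':=\bR\otimes\Sym(Z_{\ge2}\oplus dZ_{\ge2}).$$
The map extends to a surjection $\bR'\to\tilde A$, and we let $\fa$ be its kernel. As a graded algebra, $\bR'=\tilde A\otimes\Sym(Y)$ with $\fa=(Y)$. Here $Y$ is isomorphic to the sum of $dZ_{\ge2}$ and the generators of $\bR$ of rank $\ge2$. So the part of $Y$ of rank $m$ lies in degrees $\ge m-2$ and has weights in $[0,m]^r$.

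The module $\fa/\fa^2$ is free over $\tilde A$ on $Y$, and $\fa^j/\fa^{j+1}$ is its $j$th symmetric power. Let $N$ be a minimal complex obtained from $A\otimes_{\tilde A}\fa/\fa^2$ by splitting off a contractible summand. Then (i) holds, and $N_d$ is generated in ranks $\le d+2$.

As $\bR'\to\tilde A$ is an isomorphism on $H_0$ and $\tilde A$ has no higher homology, $H_0(\fa)=0$ and $H_1(\fa)=H_1(\bR)$. Hence $H_0(N)=0$, and $N_0=0$ by minimality. The filtration by powers of $\fa$ is finite in each rank, so (i) gives $H_0(\fa^2)=0$. Thus $H_1(N)$ is a quotient of $H_1(\bR)$. By Lemma \ref{lem:A} and minimality, $N_1$ is generated in ranks $\le2$. For $d\ge2$ we have $d+2\le2d$.
\end{proof}

\subsection{Step 2: Its homology sheaves} Put $\cU_d:=\cH_d(N)$. All the sheaves that occur are equivariant and coherent, hence locally free. So the K\"unneth formula computes the homology sheaves of tensor and symmetric powers of $N$.

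\begin{lemma}\label{lem:sheaves}
\begin{enumerate}[(i)]
\item The spectral sequence of sheaves $\Sym^j(\cU_*)\Rightarrow\cH_*$ associated to the filtration by powers of $\fa$ degenerates. For $d\ge1$, the fiber of $\cU_d$ on $X_a$ is $U_d$ as an $L$-module.
\item If $0<a<r$, then $\cU_1\cong\cU$ on $X_a$.
\item If $d_1+\cdots+d_j=e$ and $\cD$ is dominant, then $\cU_{d_1}\otimes\cdots\otimes\cU_{d_j}\otimes\cD(2e-1)$ has no higher cohomology.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We work in the fiber at the base point and use induction on $d\ge1$. Suppose that $\cU_e$ has fiber $U_e$ for $1\le e<d$. By Proposition \ref{prop:stable}, the first page and the abutment then have the same dimension in degree $d-1$. So all differentials out of degree $d$ vanish, and $\cH_d\to\cU_d$ is surjective. Its kernel is the second step of the filtration. This kernel contains all products of classes of positive degree. It is also spanned by them, since the first page is generated by the $\cU_e$. Thus the fiber of $\cU_d$ is the space of indecomposables in degree $d$, which is $U_d$ by Proposition \ref{prop:stable}.

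(ii) By (i), $\cU_1$ is an extension of $\cQ^*$ by $\Sym^2\cQ^*\otimes\cS$. By Lemma \ref{lem:N}(ii), $\cU_1(2)$ is globally generated. But $\Sym^2\cQ^*\otimes\cS(2)$ has no sections by Bott's theorem, so the extension does not split.

(iii) There is nothing to prove on components that are points. For $d\ge2$ the bundle $\cU_d(2d)$ is dominant, since its composition factors have $\theta_a-\theta_{a+1}\ge2d-(d+2)$. We absorb these factors into $\cD$ and apply Proposition \ref{prop:vanishing}.
\end{proof}

\subsection{Step 3: Comparison with global sections}

\begin{lemma}\label{lem:extension}
Let $0\to C'\to C\to C''\to0$ be an exact sequence whose connecting maps $\cH_k(C'')\to\cH_{k-1}(C')$ all vanish. If $C'$ and $C''$ are good, so is $C$.
\end{lemma}

\begin{proof}
Let $n\ge2k+3$. Then $\gamma_{k-1,n}$ is injective for $C'$, so the connecting map $H_k(C'')_n\to H_{k-1}(C')_n$ vanishes. Thus $H_k(C')_n\to H_k(C)_n\to H_k(C'')_n\to0$ is exact. It maps to the left exact sequence of global sections of $0\to\cH_k(C')(n)\to\cH_k(C)(n)\to\cH_k(C'')(n)\to0$. A diagram chase gives both assertions.
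\end{proof}

\begin{proposition}\label{prop:good}
For all $j\ge0$, the complex $N^{\otimes_Aj}$ is good.
\end{proposition}

\begin{proof}
The case $j=0$ follows from Lemma \ref{lem:A}. Suppose that $C=N^{\otimes j}$ is good. Filter $C$ by its truncations and tensor with $N$. The pieces are quasi-isomorphic to $N\otimes_AH_e(C)[e]$, and only finitely many of them matter in each degree. The connecting maps vanish on sheaves, by the K\"unneth formula. By Lemma \ref{lem:extension}, it is enough to show that each piece is good.

Put $\cF=\cH_e(C)$, and let $\mathcal N$ be the complex of bundles associated to $N$. Fix $d\ge1$ and put $k=d+e$. The map $\gamma_{k,n}$ for our piece is the composite
$$H_d(N\otimes_AH_e(C))_n\xrightarrow{\ \phi\ }H_d\left(H^0(X;\mathcal N\otimes\cF(n))\right)\xrightarrow{\ \psi\ }H^0(X;\cU_d\otimes\cF(n)).$$

The map $\phi$ is induced by the chain map which in degree $i$ is the sum, over $m\le2i$, of
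$$Y_{m,i}\otimes H_e(C)_{n-m}\longrightarrow Y_{m,i}\otimes H^0(X;\cF(n-m)).$$
Since $C$ is good, this is surjective for $n\ge2(i+e)+3$ and injective for $n\ge2(i+e)+5$. If $n\ge2k+3$, the chain map is surjective in degree $d$ and injective in degree $d-1$, so $\phi$ is surjective. If $n\ge2k+5$, it is injective in degree $d$ and surjective in degree $d+1$, so $\phi$ is injective.

For $\psi$, let $\mathcal B_i\subseteq\mathcal Z_i\subseteq\mathcal N_i$ be the boundaries and cycles. Consider the exact sequences of bundles
$$0\to\mathcal B_d\to\mathcal Z_d\to\cU_d\to0,\qquad0\to\mathcal Z_{d+1}\to\mathcal N_{d+1}\to\mathcal B_d\to0.$$
They show that $\psi$ is surjective if $H^1(X;\mathcal B_d\otimes\cF(n))=0$, and injective if $H^1(X;\mathcal Z_{d+1}\otimes\cF(n))=0$. The bundle $\mathcal N_i$ is a sum of bundles $Y_{m,i}\otimes\cO(-m)$ with $m\le i+2$. So $\mathcal N_i(2i+4)$ is dominant by Lemma \ref{lem:dominant}, and hence so are $\mathcal B_d(2d+4)$ and $\mathcal Z_{d+1}(2d+6)$. Moreover, $\cF$ is a sum of tensor products as in Lemma \ref{lem:sheaves}(iii). Therefore the first $H^1$ vanishes for $n\ge(2d+4)+(2e-1)=2k+3$, and the second for $n\ge2k+5$.
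\end{proof}

\begin{theorem}\label{thm:sections}
For $n\ge2k+5$, the map
$$H_k(\Aut(F_n);\Lambda(H\otimes E))\longrightarrow H^0(X;\cH_k(n))$$
is an isomorphism, and $\cH_k(n)$ has no higher cohomology.
\end{theorem}

\begin{proof}
Each $\Sym_A^jN$ is a direct summand of $N^{\otimes j}$, so it is good. It vanishes in degrees below $j$, so $H_k(\bR')=H_k(\bR'/\fa^{k+1})$. By Lemmas \ref{lem:sheaves}(i) and \ref{lem:extension}, $\bR'$ is good. The sheaf $\cH_k$ is filtered by direct summands of sums of tensor products $\cU_{d_1}\otimes\cdots\otimes\cU_{d_j}$ with $\sum d_i=k$. So the last claim follows from Lemma \ref{lem:sheaves}(iii).
\end{proof}

\subsection{Step 4: Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Both sides are additive functors on a semisimple category whose simple objects are absolutely irreducible. So it suffices to compare dimensions for irreducible $V$. After twisting by an even power of $\det$, we may assume that $V^*=\bS_wH$ with $w_n\ge1$. Choose $r\ge w_1+2$. By \eqref{eq:Howe} and Theorem \ref{thm:sections}, the dimension of $H^k(\Aut(F_n);V)$ is the multiplicity of $\bS_{w'}E$ in the Euler characteristic $\chi(X;\cH_k(n))$.

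By Proposition \ref{prop:stable}, the center of $G$ acts on $\cH_k(n)|_{X_a}$ with weight $na-k$. So only $a=(|w|+k)/n$ can contribute, and this number satisfies $0<a<r$. The center of $\GL_n$ acts on $W_k(n)$ with weight $k$. So if $a$ is not an even integer, both sides of the theorem vanish.

Suppose that $a$ is an even integer. The Euler characteristic depends only on the composition factors of $\cH_k$, which are listed in Proposition \ref{prop:stable}. By \eqref{eq:size}, they satisfy the hypothesis of Lemma \ref{lem:transfer}. By that lemma and \eqref{eq:Euler}, the multiplicity we want is that of $\bS_wH\otimes\det^{-a}$ in $W_k(n)^*$. This is the multiplicity of $V\otimes\det^a$ in $W_k(n)$. All multiplicities in $W_k(n)$ arise in this way, so they are nonnegative, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Part (i) follows from Theorem \ref{thm:A} by comparing central characters. For (ii), let $k=p-q$.

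\emph{Surjectivity.} Choose an even $a\ge p$ and $r\ge a+q$. Up to signs, $K^{p,q}(n)^*$ is a multilinear weight space of $B_n$. On the corresponding weight space of $H_k(\bR)_n$, the center of $G$ has weight $na-k$. By Theorem \ref{thm:sections}, this weight space injects into the sections over $X_a$, and hence into the sections over the dense open set $X_a^\circ$. By \eqref{eq:Theta}, this says that stabilization is injective in homology. Dually, restriction is surjective.

\emph{Injectivity for $n\ge2p-q=p+k$.} It suffices to show that $\dim\Hom_{\GL_n}(W_k(n),K^{p,q}(n))$ is independent of $n$ in this range. This number is a fixed linear combination of the dimensions of the spaces
$$\Hom_{\GL_n}\left(\bS_{\lambda/\zeta}H\otimes\bS_{\mu/\zeta'}H^*,K^{p,q}(n)\right),\qquad|\mu|\le k.$$
Each of these is cut out by symmetric group idempotents from $\mathrm{End}_{\GL_n}(H^{\otimes t})$, where $t=p+|\mu|-|\zeta|\le p+k$. For $n\ge t$ this algebra is $\bQ[\Sigma_t]$.

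\emph{Non-injectivity for $n<2p-q$.} Take $a=2$ and $r=3$, and choose basis vectors $f\in E_1^*$ and $e\in E_0$. Consider $x=f\otimes e\in U_0$ and $s=f\in U_1$ as elements of $\Theta$. Then $x^qs^k$ is a stable homology class with coefficients in the natural direct summand $\Lambda^pH^*\otimes\Lambda^qH$ of $K^{p,q}(n)^*$. A class coming from rank $n$ extends to a section of $\cH_k(n)$. So it has a pole of order at most $n$ along the irreducible divisor $\{\sigma=0\}$ of $X_a$.

The nonconstant function $x$ has a pole along this divisor. By Proposition \ref{prop:vanishing}, the bundle $\cH_1(1)\cong\cU(1)$ has no higher cohomology. Its Euler characteristic is $\Lambda^{a-1}E-\Lambda^{a-1}E=0$ by Bott's theorem, so it has no sections. Thus $s$ has a pole of order at least two. By Proposition \ref{prop:stable} and homogeneity, $\bigoplus_k\cH_k$ is locally a polynomial algebra over $\cO$, so orders of poles add. Hence $x^qs^k$ has a pole of order at least $q+2k=2p-q$, and does not come from rank $n$.
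\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $n'\ge n$. By \eqref{eq:size}, every term $[\lambda;\mu]_{n'}$ that occurs in $W_k(n')$ has $l(\lambda)+l(\mu)\le3k\le n'$. It therefore equals $V_{\lambda\mu}(n')\neq0$ by \cite{Koi}. For the pair $(\lambda,\mu)$ in the theorem, the congruence $k\equiv|\lambda|-|\mu|\pmod{2n'}$ forces equality. So Theorem \ref{thm:A} gives the stated dimension for every $n'\ge n$.

It remains to prove surjectivity when $k=p-q$, where $p=|\lambda|$ and $q=|\mu|$. The inclusion of the traceless tensors of a given symmetry type is compatible with stabilization. Its dual is a surjection $K^{p,q}(n)\to V_{\lambda\mu}(n)$ of coefficient systems, which splits for each $n$. So surjectivity follows from Theorem \ref{thm:B}(ii).
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

\noindent We now prove Proposition \ref{prop:vanishing}. Lemma \ref{lem:transfer} will turn it into the exactness of certain graded pieces of the Koszul complex of a Lov\'asz--Saks--Schrijver ideal; see \cite{CW} for these ideals. We do not need the whole Koszul complex to be exact. The bundle $\cT(1)$ is the first jet bundle of $\cO(1)$, and its symmetric powers were studied by Landsberg and Weyman \cite{LW}. Here we need its tensor powers. We may extend scalars to $\overline{\bQ}$.

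\subsection{An acyclicity criterion} We use the following standard consequence of the theory of depth.

\begin{lemma}\label{lem:acyclic}
Let $C$ be a bounded complex of finitely generated free modules over the coordinate ring of an affine space, and let $\delta\in\bZ$. Suppose that the affine space is a finite union of locally closed sets $Z$, such that the fiber of $C$ at any closed point of $Z$ has no homology above degree $\delta+\codim Z$. Then $C$ has no homology above degree $\delta$.
\end{lemma}

\begin{proof}
Let $H_s(C)$ be the top nonzero homology. Let $\mathfrak p$ be a minimal prime of its support, with height $h$ and residue field $\kappa$. Then $H_s(C)_{\mathfrak p}$ has finite length over a regular local ring of dimension $h$, so $\Tor_h(H_s(C),\kappa)\ne0$. This is the corner term of the universal coefficient spectral sequence, so $H_{s+h}(C\otimes\kappa)\ne0$. By semicontinuity, the same holds at every closed point of $V(\mathfrak p)$. Some $Z$ contains a dense open subset of $V(\mathfrak p)$, and so has codimension at most $h$. Thus $s+h\le\delta+h$.
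\end{proof}

\subsection{Multilinear Koszul complexes} Let $\Gamma\subseteq I\times J$ be a finite bipartite graph. Let $V,V'$ be finite dimensional vector spaces, and let $\omega\in V\otimes V'$. Consider the polynomial ring
$$\bigotimes_{i\in I}\Sym V\otimes\bigotimes_{j\in J}\Sym V'.$$
For each edge $(i,j)$ we get an element $\omega_{ij}$ by placing $\omega$ in the factors $i$ and $j$. The Koszul complex on these elements is multigraded by the vertices, with the generator for $(i,j)$ having degree one at $i$ and at $j$. Let $K_\Gamma(\omega)$ be its part of degree one at every vertex.

We will use two observations repeatedly. First, in degree one at a given vertex, at most one Koszul generator at that vertex can occur. Second, specializing the variable at $i$ to a point $x\in V^*$ turns $\omega_{ij}$ into the linear form $\omega(x)\in V'$ at $j$. Linearly independent linear forms at $j$ can be \emph{eliminated}: up to quasi-isomorphism, we may omit their Koszul generators and replace $V'$ at $j$ by its quotient by their span.

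\begin{lemma}\label{lem:multilinear}
Suppose that the complement of $\Gamma$ in $I\times J$ consists of $t$ disjoint edges. Put $b(\Gamma)=\max(t,|I|+|J|-t-1)$, and let $\omega$ have rank $n$. Then $K_\Gamma(\omega)$ has no homology above degree $\delta=\max(0,b(\Gamma)-n)$.
\end{lemma}

\begin{proof}
We use induction on the number of vertices, and write $b=b(\Gamma)$. By symmetry we may assume that $1\le|J|\le|I|$. Then $|J|\le b$ and $|I|-1\le b$. The complex lies in degrees $\le|J|$, so we may assume that $n\ge1$.

Split $V$ and $V'$ into the $n$-dimensional subspaces supporting $\omega$ and complements. This decomposes $K_\Gamma(\omega)$ into copies of the complexes for induced subgraphs of $\Gamma$ and a nondegenerate $\omega$. Deleting a vertex does not increase $b$. So we may assume that $\dim V=\dim V'=n$.

Choose $i\in I$. If $t\ge1$, choose it so that there is a $j\in J$ with $(i,j)\notin\Gamma$. Let $C$ be the part of the Koszul complex of degree one at all vertices other than $i$. It is a complex of free $\Sym V$-modules having $K_\Gamma(\omega)$ as a graded piece, and we apply Lemma \ref{lem:acyclic} to it. The origin has codimension $n$, and the fiber there lies in degrees $\le|J|\le\delta+n$. It remains to show that the fiber at $x\ne0$ has no homology above degree $\delta$.

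If $t=0$, elimination shows that this fiber is quasi-isomorphic to $K_{\Gamma-i}(\bar\omega)$, where $\bar\omega\in V\otimes V'/\omega(x)$ has rank $n-1$. Since $b(\Gamma-i)=b-1$, we are done by induction.

If $t\ge1$, elimination replaces $V'$ by $V'/\omega(x)$ at every vertex of $J$ except $j$. The resulting complex is a graded piece of a complex $C'$ of free $\Sym V'$-modules, obtained by allowing any degree at $j$. We apply Lemma \ref{lem:acyclic} to $C'$. The fiber at the origin lies in degrees $\le|I|-1\le\delta+n$. The fiber at $y\ne0$ is quasi-isomorphic to $K_{\Gamma-i-j}(\bar\omega)$, where
$$\bar\omega\in V/\omega(y)\otimes V'/\omega(x).$$
We have $b(\Gamma-i-j)=b-1$. If $\omega(x,y)\ne0$, then $\bar\omega$ has rank $n-1$, so there is no homology above degree $\delta$. On the locus $\omega(x,y)=0$, which has codimension one, $\bar\omega$ has rank $n-2$. There the fiber has no homology above degree $\delta+1$, as required.
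\end{proof}

\noindent Next we add vertices at which the degree is unrestricted.

\begin{lemma}\label{lem:extra}
Let $\Gamma$ be as in Lemma \ref{lem:multilinear}, with $|I|=t+1$ and $|J|=t$. Add $p$ new vertices to $I$ and $q$ new vertices to $J$, each joined to all vertices on the other side. Let $\omega$ be nondegenerate of rank $n=t+p+q$. Then the part of the Koszul complex of degree one at all old vertices has no homology in positive degrees.
\end{lemma}

\begin{proof}
This is a complex of free modules on the space of tuples $(x_1,\ldots,x_p,y_1,\ldots,y_q)$ in $(V^*)^p\times(V'^*)^q$. We apply Lemma \ref{lem:acyclic} with $\delta=0$. The fiber is acyclic unless all $\omega(x_i,y_j)$ vanish. Stratify this vanishing locus by the dimensions $p-u$ and $q-v$ of the spans of the $x_i$ and of the $y_j$. Choosing first the two spans and then the vectors, one finds that the stratum has codimension
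$$pq+u(t+u)+v(t+v)+uv.$$
On it, the edges between new vertices contribute an exterior algebra on $pq$ generators. Every other edge has an old vertex. We bound the degrees in which these other edges give homology.

If $u=v=0$, we eliminate all edges between old and new vertices. This leaves $K_\Gamma(\bar\omega)$ with $\bar\omega$ of rank $n-p-q=t=b(\Gamma)$, which has no higher homology by Lemma \ref{lem:multilinear}.

If $u=0<v$, we eliminate the edges from the new vertices of $I$ to the old vertices of $J$. Every remaining edge has an old vertex in $I$. So what is left lies in degrees $\le t+1\le v(t+v)$. The case $v=0<u$ is similar.

If $u,v>0$, there are only $2t+1$ old vertices, and $2t+1\le u(t+u)+v(t+v)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:vanishing}}

\begin{lemma}\label{lem:jets}
Let $0<a<r$ and $t\ge0$, and let $\cD$ be dominant. Then $\cT^{\otimes t}\otimes\cQ^*\otimes\cD(t)$ has no higher cohomology.
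\end{lemma}

\begin{proof}
We may assume that $\cD$ is irreducible. Up to a power of the constant line bundle $\det E$, it is then a direct summand of a tensor product of the bundles $\Lambda^i\cQ^*(1)$ and $\Lambda^j\cS(1)$, which correspond to the fundamental weights. So it suffices to treat $\mathcal M(n)$, where $n=t+p+q$ and
$$M=T^{\otimes t}\otimes E_1^*\otimes\Lambda^{i_1}E_1^*\otimes\cdots\otimes\Lambda^{i_p}E_1^*\otimes\Lambda^{j_1}E_0\otimes\cdots\otimes\Lambda^{j_q}E_0.$$
The pieces of $M$ satisfy $\beta_1\le t+1+p\le n+1$ and $\alpha_1\le t+q\le n$. By Lemma \ref{lem:transfer}, we must show that $\cK_n(M)$ has no homology in positive degrees.

Let $M'$ be obtained from $M$ by replacing the exterior powers with tensor powers. Form vertex sets $I$ and $J$ as follows. Each factor $E_1^*$ of $M'$ gives a vertex of $I$, and each factor $E_0$ gives a vertex of $J$. Each factor $T$ gives one vertex of each, and we call the edge joining these two \emph{forbidden}. Let $\Gamma'$ be the complete bipartite graph with the forbidden edges removed. Take $V=H^*$ and $V'=H$, with $\omega$ the canonical element.

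As an $L$-module, $T=\bQ\oplus(E_1^*\otimes E_0)$. By Schur--Weyl duality, $\cK_n(M')$ is therefore a direct sum over the sets $\Xi$ of factors $T$ in which we take the summand $\bQ$. The term for $\Xi$ is the multilinear Koszul complex of the complete bipartite graph on the vertices not belonging to $\Xi$. It is twisted by the sign representations, since $B_n$ is an exterior algebra. The action of $\fu$ on $B_n$ gives the Koszul differential. The action of $\fu$ on $T^*$ gives a second differential, which deletes a forbidden edge and adds the corresponding factor to $\Xi$.

The terms with $\Xi=\emptyset$ and no forbidden edge form a subcomplex, which is $K_{\Gamma'}(\omega)$ up to the sign twist. Filter the quotient by the number of tensor factors $H$ and $H^*$. Only the second differential survives on the associated graded, and it is acyclic there. So the inclusion of this subcomplex is a quasi-isomorphism.

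To pass from $M'$ to $M$, we antisymmetrize within each exterior power. Because of the sign twist, this symmetrizes $K_{\Gamma'}(\omega)$ within the corresponding groups of vertices. By polarization, the result is the piece of the complex in Lemma \ref{lem:extra} with degrees $i_1,\ldots,i_p,j_1,\ldots,j_q$ at the new vertices. It has no homology in positive degrees.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
The bundles $\cQ^*(1)$ and $\cD_1=\Lambda^2\cQ^*\otimes\cS(2)$ are dominant. By \eqref{eq:U}, $\cU(2)$ has the left resolution $\cD_1\to\cT\otimes\cQ^*(2)$. Hence $\cU^{\otimes j}\otimes\cD(2j-1)$ has a finite left resolution by direct sums of the bundles
$$(\cT\otimes\cQ^*(2))^{\otimes t}\otimes\cD_1^{\otimes(j-t)}\otimes\cD(-1),\qquad0\le t\le j.$$
For $t=0$, such a bundle has no higher cohomology by Lemma \ref{lem:dominant}(ii). For $t\ge1$, it equals $\cT^{\otimes t}\otimes\cQ^*\otimes\cD'(t)$, where
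$$\cD'=\cQ^*(1)^{\otimes(t-1)}\otimes\cD_1^{\otimes(j-t)}\otimes\cD$$
is dominant. So it has no higher cohomology by Lemma \ref{lem:jets}. A sheaf with a finite left resolution by sheaves without higher cohomology has none itself.
\end{proof}

\end{document}
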